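\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\IP}{{\mathbb P}}
\newcommand{\IE}{{\mathbb E}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\LL}{{\mathbb L}}
\newcommand{\TT}{{\mathbb T}}
\newcommand{\GG}{{\mathcal G}}
\newcommand{\DD}{{\mathcal D}}
\newcommand{\RR}{{\mathcal R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\1}[1]{{\mathbf 1}{\{#1\}}}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\dist}{dist}
\allowdisplaybreaks

\newtheorem{theo}{Theorem}[section]
\newtheorem{lem}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{rem}[theo]{Remark}

\title{On the probability that a random walk\\ covers a planar graph}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $T$ be the cover time of simple random walk on a planar or toroidal graph with $n$ vertices, edge set $E$ and degrees at most~$d$. We prove that, for all $\theta\geq 2$,
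\[
 \IP\big[T\leq\theta|E|\big]\leq 2\exp\Big(-n\,\theta^{-C}e^{-\sqrt{2\pi\theta\cot(\pi/d)}}\Big),
\]
and that the honeycomb, square and triangular tori attain this bound up to the power of~$\theta$. For $d=3,4,6$ we obtain the best constant in the Jonasson--Schramm lower bound $cn\ln^2n$ for planar graphs. This settles a conjecture of Dembo, Peres, Rosen and Zeitouni: their predicted constant is correct for graphs of average degree $d-o(1)$, and is too large by the factor $d/2$ in general. The same method shows that, on every graph, covering within $\theta n$ steps has probability at most $2\exp(-n\theta^{-C}e^{-\theta})$, which is the coupon collector's rate.
\\[.3cm]\textbf{Keywords:} cover time, range, planar graph, large deviations, Gaussian free field
\\[.3cm]\textbf{AMS 2010 subject classifications:} Primary 60J10. Secondary 05C81, 60F10, 60G15.
\end{abstract}

\section{Introduction and results}

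We first set up the notation and define the cover time, the subject of this paper. The starting point is the work~\cite{GPV} of Gantert, Popov and Vachkovskaia on the range of the planar walk conditioned to avoid the origin. They show that this range has large holes, and point out that the opposite event, the complete filling of a large set, is rare. Here we determine how rare an early complete filling is for two-dimensional walks, and on which graphs it is easiest.

Let $G=(V,E)$ be a finite connected simple graph with $n\geq2$ vertices. Simple random walk $(S_k,k\geq0)$ on $G$ has transition probabilities $P(u,v)=1/\deg u$ for $u\sim v$, and $\IP_x,\IE_x$ refer to the walk started at~$x$. Its cover time is
\[
 T=\min\big\{k:\{S_0,\ldots,S_k\}=V\big\}.
\]
For $d\geq3$, let $\GG_d$ be the class of such graphs which have degrees at most~$d$ and can be drawn on the torus without crossings. It contains all connected planar graphs with degrees at most~$d$. Put
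\[
 \kappa=\kappa_d=2\pi\cot\frac{\pi}{d}.
\]
Unless stated otherwise, $c$ and $C$ are positive constants that depend only on~$d$ and may change from line to line.

For $d\in\{3,4,6\}$, tile the plane by regular $d$-gons of inradius~$1$, and join the centres of two tiles when they share a side. The resulting graphs $\LL_d$ are the honeycomb, square and triangular lattices. With $\Gamma$ the group of translations of the tiling, we write $\TT_{d,N}=\LL_d/N\Gamma$ for the corresponding torus.

On the square torus, $T\sim\kappa^{-1}|E|\ln^2n$ in probability~\cite{DPRZ}. The second-order term was found in~\cite{Abe} and the limit law in~\cite{Zhou} (see~\cite{DRZ,LS} for related models). Much less is known for general planar graphs. Jonasson and Schramm~\cite{JS} proved that $\IE_xT\geq c\,n\ln^2n$. Dembo, Peres, Rosen and Zeitouni conjectured in Section~9 of~\cite{DPRZ} that, for $d=3,4,6$, the asymptotically best constant here is
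\begin{equation}
\label{conj}
 \frac{d}{4\pi}\tan\frac{\pi}{d}=\frac{d}{2\kappa},
\end{equation}
the value for the lattice~$\LL_d$.

The main result of this paper is a bound on the whole lower tail of~$T$.

\begin{theo}
\label{t_main}
For every $d\geq3$ there is $C$ such that, for all $G\in\GG_d$, $x\in V$ and $\theta\geq2$,
\[
 \IP_x\big[T\leq\theta|E|\big]\leq 2\exp\big(-n\,\theta^{-C}e^{-\sqrt{\kappa\theta}}\big).
\]
\end{theo}

To read this bound, note that $\theta$ steps per edge are just enough to cover a lattice torus with about $e^{\sqrt{\kappa\theta}}$ vertices. The theorem says that, whatever the graph, the walk pays a price for each group of that many vertices. The lattices do not pay more.

\begin{theo}
\label{t_lower}
Let $d\in\{3,4,6\}$ and $G=\TT_{d,N}$. There is $C$ such that, for all $x\in V$ and $C\leq\theta\leq\kappa^{-1}\ln^2n$,
\[
 \IP_x\big[T\leq\theta|E|\big]\geq\exp\big(-n\,\theta^{C}e^{-\sqrt{\kappa\theta}}\big).
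\]
\end{theo}

The closest earlier result is due to Comets, Gallesco, Popov and Vachkovskaia~\cite{CGPV}: on $\TT_{4,N}$, for fixed $\beta\in(0,1)$,
\[
 \IP\Big[T\leq\frac4\pi\beta N^2\ln^2N\Big]=\exp\big(-N^{2(1-\sqrt\beta)+o(1)}\big)
\]
(see also~\cite{CP} for deviation probabilities for independent excursions). Theorems~\ref{t_main} and~\ref{t_lower} replace $N^{o(1)}$ by $(\ln N)^{O(1)}$, and they apply at all times from linear ones up to the cover time. The upper bound now holds, with the same constant in the exponent, on every graph in~$\GG_4$.

Next, we answer the question from~\cite{DPRZ}.

\begin{theo}
\label{t_const}
The following hold.
\begin{itemize}
\item[(i)] For $d\geq3$, $G\in\GG_d$ with $n\geq C$, and $x\in V$,
\[
 \IP_x\big[T\geq\kappa^{-1}|E|(\ln n-C\ln\ln n)^2\big]\geq1-\frac1n .
\]
\item[(ii)] For $d\in\{3,4,6\}$ there are two sequences of planar graphs in $\GG_d$, with $n\to\infty$, for which
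\[
 \max_x\IE_xT\leq(1+o(1))\,\kappa^{-1}|E|\ln^2n .
\]
Along the first $|E|/n\to d/2$, and along the second $|E|/n\to1$.
\end{itemize}
\end{theo}

Part~(i) is Theorem~\ref{t_main} with $\sqrt{\kappa\theta}=\ln n-C'\ln\ln n$ and $C'$ large. By~\cite{Abe}, the term $\ln\ln n$ cannot be removed. Thus, for $d=3,4,6$, the conjectured value~\eqref{conj} is the best constant among planar graphs in $\GG_d$ of average degree $d-o(1)$. Among all planar graphs in $\GG_d$, since $|E|\geq n-1$, the best constant is
\[
 \frac1\kappa=\frac1{2\pi}\tan\frac\pi d .
\]

\begin{rem}
We do not determine the correct power of $\theta$ in Theorems~\ref{t_main} and~\ref{t_lower}. Nor do we claim that $\kappa_d$ is optimal for $d\notin\{3,4,6\}$.
\end{rem}

The method also applies without planarity or a degree bound. Feige~\cite{Feige} proved that $\IE_xT\geq(1-o(1))n\ln n$ on every graph. Benjamini conjectured that, for fixed~$\theta$, covering in $\theta n$ steps has probability at most $e^{-c(\theta)n}$. This was proved in~\cite{BGM} for bounded degrees, and in general by Dubroff and Kahn~\cite{DK}. We identify $c(\theta)$ up to a power of~$\theta$.

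\begin{theo}
\label{t_general}
There is an absolute constant $C$ such that, for every finite connected simple graph, $x\in V$ and $\theta\geq2$,
\[
 \IP_x[T\leq\theta n]\leq2\exp\big(-n\,\theta^{-C}e^{-\theta}\big).
\]
\end{theo}

On the complete graph, Poissonization shows that this probability is at least $\exp(-Cne^{-\theta})$ for $C\leq\theta\leq\ln n$. So the factor $e^{-\theta}$ is optimal.

Let us also return to the walk $\widehat S$ of~\cite{GPV}. It is the Doob transform of simple random walk on $\Z^2$ by the potential kernel $a(x)=\frac2\pi\ln|x|+O(1)$, started at a neighbour of the origin. Remark~1.6 of~\cite{GPV} indicates the bound $N^{-2+\delta}$ for the following probability.

\begin{theo}
\label{t_cond}
Let $D\subset\R^2\setminus\{0\}$ be a closed disk. There is $C=C(D)$ such that, for large~$N$, the probability that $\widehat S$ visits every site of $ND\cap\Z^2$ is at most $N^{-2}\ln^CN$.
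\end{theo}

The proofs rest on two facts about Gaussian fields. Let $R(u,v)$ be the effective resistance in~$G$. A \emph{free field} is a centred Gaussian field $\eta$ on $V$ with $\IE(\eta(u)-\eta(v))^2=R(u,v)$. The quantity
\[
 M(A)=\IE\max_{v\in A}\eta(v)
\]
does not depend on the choice of~$\eta$. For $\lambda>0$ and $f:V\to\R$, put
\[
 \DD(f)=\sum_{\{u,v\}\in E}(f(u)-f(v))^2,\qquad
 \|f\|_\lambda^2=\DD(f)+\lambda\sum_v f(v)^2\deg v .
\]
The \emph{massive} field $\eta^\lambda$ has density proportional to $\exp(-\frac12\|f\|_\lambda^2)$. Let $(X_k)$ be a simple random walk started from the stationary law $\deg v/(2|E|)$, independent of the fields. For an integer $s\geq1$, set
\[
 W=\max_{0\leq k\leq s}\eta^\lambda(X_k).
\]

\begin{prop}
\label{p_tail}
There is an absolute constant $C_0\geq1$ such that, on every graph, for all $x\in V$, $s\geq1$ and $t,\lambda,\alpha>0$,
\[
 \IP_x[T\leq t]\leq\frac{5}{1\wedge\alpha^2\lambda}
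 \exp\Big(\lambda t-\frac{\lambda|E|}{1+C_0\lambda s}\,\IE(W-\alpha)_+^2\Big).
\]
\end{prop}

\begin{prop}
\label{p_width}
For $G\in\GG_d$ and every nonempty $A\subset V$,
\[
 M(A)\geq\kappa^{-1/2}\big(\ln|A|-C\ln\ln(|A|+2)\big).
\]
\end{prop}

The link between cover times and the free field is due to Ding, Lee and Peres~\cite{DLP}, and was made asymptotically exact in~\cite{Ding,Zhai}. Proposition~\ref{p_tail} is a large deviation version of it, in which the whole graph is replaced by the range of a short walk. Both propositions are proved in the next section.

\section{Some auxiliary facts and proofs of Propositions~\ref{p_tail} and~\ref{p_width}}

We use two standard Gaussian facts~\cite{BLM}. If $F$ is a $1$-Lipschitz function of a standard Gaussian vector, then $\Var F\leq1$ and
\begin{equation}
\label{conc}
 \IP[F\leq\IE F-y]\leq e^{-y^2/2},\qquad y\geq0 .
\end{equation}
The Sudakov--Fernique inequality states that the expected maximum of a centred Gaussian vector is a nondecreasing function of the variances of its increments. For electrical networks we refer to~\cite{LP}. In particular, $R$ is a metric, and $R(u,v)$ is the least energy $\sum_eI(e)^2$ of a unit flow $I$ from $u$ to~$v$. The minimizing flow satisfies $|I(e)|\leq1$.

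We also need two results of Zhai~\cite{Zhai}. First, his Theorem~1.1 implies that
\begin{equation}
\label{zhai_up}
 \IE_xT\leq|E|\big(M(V)+C\sqrt{R_{\max}}\big)^2,\qquad R_{\max}=\max_{u,v}R(u,v).
\end{equation}
Second, take a finite connected network with conductances $c_{uv}$ and a vertex~$o$, and let $\eta$ be its free field with $\eta(o)=0$. Run from $o$ the continuous-time walk with jump rates $c_{uv}$ until it has spent time $\alpha^2/2$ at~$o$. Theorem~3.1 of~\cite{Zhai} (see also~\cite{Lupu}) states that the vector of times spent at the vertices is stochastically dominated by $\big(\frac12(\eta(v)+\alpha)_+^2\big)_v$.

\begin{lem}
\label{l_dom}
In this network, let $x$ be a neighbour of $o$, and let $p$ be the probability that the walk started at $x$ visits all of a set $A\not\ni o$ before~$o$. Then
\[
 p\leq\frac{3}{1\wedge\alpha^2c_{ox}}\,\IP\big[\max\nolimits_A\eta\leq\alpha\big].
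\]
\end{lem}

\begin{proof}
The number of excursions from $o$ that begin with a step to $x$ and cover $A$ is Poisson with mean $\alpha^2c_{ox}p/2$. By the domination and the symmetry of~$\eta$, we get $1-e^{-\alpha^2c_{ox}p/2}\leq\IP[\max_A\eta\leq\alpha]$. Now use $1-e^{-y}\geq2y/3$ for $0\leq y\leq1/2$.
\end{proof}

Write $\osc f=\max_{k\leq s}|f(X_k)-f(X_0)|$. The next bound comes from the forward-backward martingale decomposition of~\cite{LZ}, in the discrete form used in~\cite{NPSS}.

\begin{lem}
\label{l_osc}
There is an absolute constant $C_0\geq1$ such that, for all $f:V\to\R$,
\[
 \IE(\osc f)^2\leq C_0s\,\frac{\DD(f)}{2|E|}.
\]
\end{lem}

\begin{proof}
Let $b=Pf-f$, and set
\[
 D_j=f(X_j)-f(X_{j-1})-b(X_{j-1}),\qquad D'_j=f(X_{j-1})-f(X_j)-b(X_j).
\]
Then $D_1,\ldots,D_s$ are martingale differences, and by reversibility so are $D'_s,\ldots,D'_1$. Moreover,
\[
 2\big(f(X_k)-f(X_0)\big)=\sum_{j\leq k}(D_j-D'_j)+b(X_0)-b(X_k).
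\]
Each of $D_j$, $D'_j$, $b(X_j)$ has second moment at most $\IE(f(X_1)-f(X_0))^2=\DD(f)/|E|$. Apply Doob's inequality to the two sums, and bound $\max_kb(X_k)^2$ by $\sum_kb(X_k)^2$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p_tail}]
Add a vertex $o$, joined to each $v\in V$ by an edge of conductance $\lambda\deg v$. The free field of this network that vanishes at $o$ is~$\eta^\lambda$. Before hitting~$o$, the network walk is a simple random walk which survives each step independently with probability $1/(1+\lambda)$. So Lemma~\ref{l_dom} gives
\begin{equation}
\label{kill}
 e^{-\lambda t}\,\IP_x[T\leq t]\leq\frac3{1\wedge\alpha^2\lambda}\,\IP\big[\max\nolimits_V\eta^\lambda\leq\alpha\big].
\end{equation}
Define
\[
 \Delta=\min\big\{\|f\|_\lambda: f\geq\eta^\lambda-\alpha\text{ on }V\big\}.
\]
The field $\eta^\lambda$ is a standard Gaussian vector in $(\R^V,\|\cdot\|_\lambda)$, and $\Delta$ is its distance to the set of functions bounded above by~$\alpha$. By~\eqref{conc} and $\Var\Delta\leq1$,
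\begin{equation}
\label{wall}
 \IP\big[\max\nolimits_V\eta^\lambda\leq\alpha\big]=\IP[\Delta=0]\leq e^{-(\IE\Delta)^2/2}\leq e^{1/2}e^{-\IE\Delta^2/2}.
\end{equation}
Now fix $\eta^\lambda$ and let $f$ be the minimizer. Then $(W-\alpha)_+\leq|f(X_0)|+\osc f$. Averaging over the walk only, Lemma~\ref{l_osc} and the Cauchy--Schwarz inequality give
\begin{align*}
 \IE\big((W-\alpha)_+^2\mid\eta^\lambda\big)
 &\leq\frac1{2|E|}\Big(\Big(\sum_vf(v)^2\deg v\Big)^{1/2}+\big(C_0s\DD(f)\big)^{1/2}\Big)^2\\
 &\leq\frac{1+C_0\lambda s}{2\lambda|E|}\,\Delta^2 .
\end{align*}
Take expectations, and insert the result into~\eqref{wall} and~\eqref{kill}.
\end{proof}

We turn to the geometry. The constant $\kappa$ comes from the following inequality.

\begin{lem}
\label{l_polygon}
Let $\Pi$ be a regular $d$-gon and $F\in H^1(\Pi)$. Let $F_j$ be the average of $F$ over the $j$th side. If $I_1+\cdots+I_d=0$, then
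\[
 \Big(\sum_jI_jF_j\Big)^2\leq\frac{\kappa}{4\pi}\sum_jI_j^2\int_\Pi|\nabla F|^2 .
\]
\end{lem}

\begin{proof}
Choose $\psi_1,\ldots,\psi_d$ with zero sum and $\psi_{j+1}-\psi_j=I_j$ (indices modulo~$d$). Let $\psi$ equal $\psi_j$ at the $j$th corner and $0$ at the centre, and be affine on each of the $d$ triangles spanned by the centre and a side. By Stokes' theorem,
\[
 \sum_jI_jF_j=\oint_{\partial\Pi}F\,d\psi=\int_\Pi dF\wedge d\psi .
\]
So it suffices to bound the energy of~$\psi$. With $\omega=\pi/d$, the cotangent formula for the energy of an affine function on a triangle gives
\[
 \int_\Pi|\nabla\psi|^2=\frac{\cot2\omega}2\sum_jI_j^2+\tan\omega\sum_j\psi_j^2 .
\]
The spectral gap of the $d$-cycle gives $\sum_jI_j^2\geq4\sin^2\omega\sum_j\psi_j^2$. Finally,
\[
 \frac{\cot2\omega}2+\frac{\tan\omega}{4\sin^2\omega}=\frac{\cot\omega}2=\frac\kappa{4\pi}. \qedhere
\]
\end{proof}

In~\cite{JS}, resistances are bounded from below by means of a circle packing. We follow that idea, but obtain the disks by uniformizing a surface glued from regular polygons (cf.~\cite{GR} for such surfaces). In this way no multiplicative constant is lost.

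\begin{lem}
\label{l_disks}
Let $G\in\GG_d$. There are a flat surface $\C/\Lambda$, where $\Lambda$ is a lattice or $\{0\}$, points $z_v\in\C/\Lambda$ and numbers $r_v>0$, such that for all $u\neq v$
\[
 \dist(z_u,z_v)\geq\frac{r_u+r_v}4,\qquad
 \kappa R(u,v)\geq\ln\frac{\dist(z_u,z_v)^2}{r_ur_v}-C .
\]
\end{lem}

\begin{proof}
For each vertex $v$ take a regular $d$-gon $\Pi_v$ of inradius~$1$. Label $\deg v$ of its sides by the edges at~$v$, in the cyclic order given by the drawing of~$G$. Glue the sides with equal labels, respecting the orientation. Close each remaining boundary circle by equilateral triangles with a common apex. The result is a closed polyhedral surface of genus $0$ or~$1$. In the genus zero case, remove one corner. The uniformization theorem then gives a conformal bijection $\Phi$ onto some $\C/\Lambda$.

Let $z_v$ and $r_v$ be the values of $\Phi$ and $|\Phi'|$ at the centre of~$\Pi_v$. On the inscribed disk of~$\Pi_v$, the map $\Phi$ lifts to a univalent function. By Koebe's one-quarter theorem~\cite{Pom}, the image of this disk contains the open ball of radius $r_v/4$ around~$z_v$. These images are disjoint, which proves the first claim. By the growth theorem, the concentric disk of radius $1/20$ is mapped into the ball of radius $r_v/16$.

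Fix $u\neq v$ and put $\delta=\dist(z_u,z_v)$. For $y\in\{u,v\}$ let
\[
 f_y(z)=\ln^+\frac{\delta/2}{\dist(z,z_y)\vee(r_y/16)},\qquad \ell_y=\ln\frac{8\delta}{r_y}>0 .
\]
Let $F=(f_u-f_v)\circ\Phi$ and $\ell=\ell_u+\ell_v$. The functions $f_u$ and $f_v$ are nonzero on disjoint balls. By conformal invariance, the Dirichlet integral of $F$ is at most $2\pi\ell$. Also, $F=\ell_u$ and $F=-\ell_v$ on the central disks of radius $1/20$ in $\Pi_u$ and~$\Pi_v$, respectively. Write $\|\nabla F\|_y$ for the $L^2$ norm over~$\Pi_y$, and $F_e$ for the average of $F$ over the side labelled~$e$.

Let $I$ be the unit current flow from $u$ to~$v$, and let $I_y(e)$ be the flow out of $y$ along~$e$. The numbers $\Sigma_y=\sum_{e\ni y}I_y(e)F_e$ add up to zero. For $y\in\{u,v\}$, the Poincar\'e and trace inequalities in $\Pi_y$ give $|\Sigma_y-\ell_y|\leq C\|\nabla F\|_y$. For the other~$y$, Lemma~\ref{l_polygon} gives
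\[
 |\Sigma_y|\leq\Big(\frac\kappa{4\pi}\sum_{e\ni y}I(e)^2\Big)^{1/2}\|\nabla F\|_y .
\]
Summing over $y$ and applying the Cauchy--Schwarz inequality, we obtain
\[
 \ell\leq\Big(\frac{\kappa}{2\pi}R(u,v)+C\Big)^{1/2}(2\pi\ell)^{1/2}.
\]
Hence $\ell\leq\kappa R(u,v)+C$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p_width}]
We may assume that $m=|A|$ is large. Since $M(\{u,v\})=\sqrt{R(u,v)/2\pi}$, we may also assume that $\kappa R(u,v)\leq2\pi\ln^2m$ for all $u,v\in A$. Lemma~\ref{l_disks} then gives $|\ln(r_u/r_v)|\leq C\ln^2m$ on~$A$.

We pass to a subset three times. First, for some~$r$, at least $cm/\ln^2m$ vertices of $A$ have $r_v\in[r,2r]$; keep these. Second, if $\Lambda$ is a lattice, lift the points to its Voronoi cell~$K$. This cell is convex and symmetric, so it is covered by $25$ translates of $K/2$. Within one translate, Euclidean distances equal distances in $\C/\Lambda$; keep the translate with the most points. Third, the points are $r/2$-separated, so a fraction $cL^{-2}$ of them is $Lr$-separated. Take $L$ to be a large constant and rescale by~$Lr$. We obtain $A'\subset A$ with $m'=|A'|\geq cm/\ln^2m$, and points $y_v\in\C$, such that for distinct $u,v\in A'$
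\begin{equation}
\label{sep}
 |y_u-y_v|\geq1,\qquad \kappa R(u,v)\geq2\ln|y_u-y_v|+3 .
\end{equation}

We now compare with a continuous version of the modified branching random walk of~\cite{BZ}. Define $k$ by $e^{2k}=m'/\ln^6m'$. Let $B_v(t)$ be the disk of diameter $e^{k-t}$ centred at~$y_v$, and let $\mathcal W$ be a white noise on $\C\times[0,k]$. Put
\[
 Y_v(t)=\int_0^t\!\!\int_{B_v(t')}|B_v(t')|^{-1/2}\,\mathcal W(dy,dt'),\qquad 0\leq t\leq k .
\]
Each $Y_v$ is a standard Brownian motion. Let $|y_u-y_v|=e^h$. If $h\geq k$, then $Y_u$ and $Y_v$ are independent. If $h<k$, the increments of $Y_v$ after time $k-h$ are independent of the whole path~$Y_u$. Since $|B_u(t)\setminus B_v(t)|\leq\frac4\pi e^{h-k+t}|B_u(t)|$, in both cases
\[
 \IE\big(Y_u(k)-Y_v(k)\big)^2\leq2h+8/\pi .
\]
By~\eqref{sep} and the Sudakov--Fernique inequality, $\sqrt\kappa\,M(A)\geq\IE\max_{A'}Y_v(k)$.

Let $\mathcal N$ be the number of $v\in A'$ for which the event
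\[
 H_v=\big\{Y_v(t)\leq2t+1\text{ for all }t\leq k,\ \ Y_v(k)\geq2k\big\}
\]
occurs. The Cameron--Martin formula and the reflection principle give
\[
 \IP[H_v]\geq e^{-2k-2}\,\IP\big[\max\nolimits_{[0,k]}Y_v\leq1,\ Y_v(k)\geq0\big]\geq ck^{-3/2}e^{-2k}.
\]
Also $\IP[H_v]\leq e^{-2k}$. For $u\neq v$ with $h<k$,
\[
 \IP[H_u\cap H_v]\leq\IP[H_u]\,\IP\big[Y_v(k)-Y_v(k-h)\geq2h-1\big]\leq e^{-2k}e^{2-2h}.
\]
As the points are $1$-separated, the sum of $e^{-2h}$ over such $v$ is at most~$Ck$. Hence $\Var\mathcal N\leq Cm'ke^{-2k}$, and by Chebyshev's inequality
\[
 \IP[\mathcal N=0]\leq Ck^4e^{2k}/m'\leq Ck^{-2}.
\]
On $\{\mathcal N=0\}$, bound the maximum from below by one fixed coordinate and use the Cauchy--Schwarz inequality. This yields
\[
 \IE\max_{A'}Y_v(k)\geq2k-C\geq\ln m-8\ln\ln m-C. \qedhere
\]
\end{proof}

The last two lemmas serve for the sharpness results. The first shows that the lattices are extremal in Lemma~\ref{l_disks}.

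\begin{lem}
\label{l_flow}
Let $d\in\{3,4,6\}$. Let $Q\subset\R^2$ be a convex set of diameter at most $\rho$ that contains a disk of radius $\rho/10$, and let $2\leq w\leq\rho/20$. Between any two vertices $u,v\in Q$ of $\LL_d$ there is a unit flow~$I$, supported within distance $w+C$ of~$Q$, such that
\[
 |I(e)|\leq\frac{C}{1+\dist(e,\{u,v\})},\qquad
 \sum_eI(e)^2\leq\frac2\kappa\ln\rho+C\ln\frac\rho w .
\]
\end{lem}

\begin{proof}
A random polygonal line defines a flow: $I(e)$ is the expected net number of its crossings of the side dual to~$e$. Let $q$ be the centre of the disk in~$Q$, and let $\zeta$ be uniform in the unit disk. Suppose first that $|u-v|\geq3w$, and take the line through
\[
 u,\quad u+w\zeta,\quad q+\rho\zeta/10,\quad v+w\zeta,\quad v .
\]
Let $I_1,\ldots,I_4$ be the contributions of its four segments.

The flow $I_1$ is the flux of the vector field
\[
 \vec V(z)=\frac{z-u}{2\pi|z-u|^2}\Big(1-\frac{|z-u|^2}{w^2}\Big)_+ .
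\]
A tile has sides of length $2\tan(\pi/d)$ and area $d\tan(\pi/d)$. So, for a constant field~$\vec V$, half the sum of the squared fluxes through its sides equals $\frac{2\pi}\kappa|\vec V|^2$ times its area. Our field satisfies $|\vec V|\leq(2\pi|z-u|)^{-1}$ and $|\nabla\vec V|\leq C|z-u|^{-2}$. Therefore $|I_1(e)|\leq C/(1+\dist(e,u))$, and $I_1$ has energy at most $\kappa^{-1}\ln w+C$.

Parametrize the second segment by $t\in[0,1]$. At time $t$ the moving point has speed at most~$2\rho$. It is uniform in a disk of radius $r_t=(1-t)w+t\rho/10$, which lies within distance $11r_t$ of~$u$. So the density of the flux at $z$ is at most
\[
 C\rho\int_0^1r_t^{-2}\,\1{|z-u|\leq11r_t}\,dt\leq\frac C{w+|z-u|}.
\]
Thus $|I_2(e)|\leq C/(w+\dist(e,u))$, and $I_2$ has energy at most $C\ln(\rho/w)$.

The same bounds hold for $I_4$ and~$I_3$, with $v$ in place of~$u$. By the pointwise bounds, every cross term involving $I_1$ or $I_4$ is $O(1)$. This proves the claim when $|u-v|\geq3w$.

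If $6\leq|u-v|<3w$, put $w'=|u-v|/3$ and use the line through $u$, $u+w'\zeta$, $v+w'\zeta$, $v$. Its middle segment contributes at most $C/w'$ to each of $O(w'^2)$ edges, and the rest is as before. If $|u-v|<6$, use a shortest lattice path.
\end{proof}

The next lemma is Matthews' bound~\cite{Mat}, with resistances in place of hitting times.

\begin{lem}
\label{l_matthews}
Consider a finite connected network whose edge conductances add up to~$\mathcal C$. Let $A$ be a set of resistance diameter at most~$D$, and let $x,y\in A$. Starting from~$x$, the expected time to cover $A$ and then reach $y$ is at most $\mathcal CD(\ln|A|+3)$.
\end{lem}

\begin{proof}
By the commute time identity and the cycle reversal identity of~\cite{CTW}, there is a function $U$ such that the expected hitting time of $v$ from $u$ equals $\mathcal CR(u,v)+U(v)-U(u)$. Order $A$ uniformly at random. Let $T_0=0$, and let $T_k$ be the time by which the first $k$ vertices have all been visited. Since $\IP[T_k>T_{k-1}]\leq1/k$, the strong Markov property gives
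\[
 \IE(T_k-T_{k-1})\leq\mathcal CD/k+\IE\big(U(S_{T_k})-U(S_{T_{k-1}})\big).
\]
Sum over $k$ and add the last passage to~$y$. The terms with $U$ telescope to $U(y)-U(x)$. This is at most $\mathcal CD$, because the hitting time of $x$ from $y$ is nonnegative.
\end{proof}

\section{Proofs of the main results}

\begin{proof}[Proof of Theorem~\ref{t_main}]
Here is the idea. We apply Proposition~\ref{p_tail} with $s$ a little larger than $e^{\sqrt{\kappa\theta}}$ and $\lambda$ a little smaller than~$1/s$. We must show that $W$ is at least about $\sqrt\theta$ in mean square. If the stationary walk returns often to its starting point, the field has a large variance, and the single value $\eta^\lambda(X_0)$ is enough. Otherwise the walk visits almost $s$ distinct vertices and the mass has little effect along its range, so Proposition~\ref{p_width} applies.

For the details, we begin with some observations that hold on every graph. Given $s\geq1$ and $\theta\geq2$, set
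\begin{equation}
\label{lambda}
 \lambda=\frac1{20C_0\theta s},\qquad\text{so that}\qquad\frac{\theta+2}{1+C_0\lambda s}\geq\theta+1 .
\end{equation}
Define
\[
 g_v=\deg v\cdot\Var\eta^\lambda(v)=\sum_{k\geq0}(1+\lambda)^{-k-1}P^k(v,v),\qquad\gamma=\sum_vg_v .
\]
Since $W\geq\eta^\lambda(X_0)$ and $(1+\lambda)^{s+2}\leq2$, we have
\begin{equation}
\label{two}
 \IE W_+^2\geq\frac\gamma{4|E|},\qquad\sum_{k=0}^{s+1}P^k(v,v)\leq2g_v .
\end{equation}
Also, for $p\in[0,1]$ and $K\geq2$, the inequality $p\leq p^{\ln2/\ln K}$ shows that
\begin{equation}
\label{absorb}
 p\leq Ke^{-y}\quad\text{implies}\quad p\leq2e^{-y\ln2/\ln K}.
\end{equation}

Now let $G\in\GG_d$ and $s=\lceil\theta^{C_1}e^{\sqrt{\kappa\theta}}\rceil$, where $C_1$ is a large constant. We claim that
\begin{equation}
\label{claim}
 \IE(W-1)_+^2\geq\theta+2 .
\end{equation}
If $\gamma\geq40\theta|E|$, then by~\eqref{two} the left side is at least $(\sqrt{10\theta}-1)^2\geq\theta+2$. So assume that $\gamma<40\theta|E|$.

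We first remove the mass. Let $\varphi_0,\ldots,\varphi_{n-1}$ be eigenfunctions of $\mathrm{Id}-P$, orthonormal for the weights $\deg v$, with eigenvalues $0=\mu_0<\mu_1\leq\cdots$. With independent standard normal variables $Z_i,Z_i'$, write
\[
 \eta^\lambda=\sum_{i\geq0}\frac{Z_i\varphi_i}{\sqrt{\mu_i+\lambda}},\qquad
 \xi=\sum_{i\geq1}\Big(\frac1{\mu_i}-\frac1{\mu_i+\lambda}\Big)^{1/2}Z_i'\varphi_i .
\]
Then $\eta=\eta^\lambda+\xi$ is a free field, and
\[
 \IE\DD(\xi)=\sum_{i\geq1}\frac\lambda{\mu_i+\lambda}\leq\lambda\gamma .
\]
Lemma~\ref{l_osc} gives $\IE(\osc\xi)^2\leq C_0s\lambda\gamma/(2|E|)\leq1$. Let $\RR=\{X_0,\ldots,X_s\}$. Since $W\geq\max_\RR\eta-\xi(X_0)-\osc\xi$ and the fields are independent of the walk,
\begin{equation}
\label{massless}
 \IE W\geq\IE M(\RR)-1 .
\end{equation}

Next, we show that $\RR$ is large. By the Cauchy--Schwarz inequality, there are at least $(s+1)^2/|\RR|$ pairs $(j,k)$ with $X_j=X_k$. So~\eqref{two} gives
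\[
 \IE\frac1{|\RR|}\leq\frac2{s+1}\sum_v\frac{\deg v}{2|E|}\,2g_v\leq\frac{80d\theta}s .
\]
By Jensen's inequality, $\IE\ln|\RR|\geq\ln s-\ln(80d\theta)$. Proposition~\ref{p_width} and~\eqref{massless} now yield
\[
 \IE W\geq\kappa^{-1/2}\big(\ln s-\ln(80d\theta)-C\ln\ln(s+3)\big)-1 .
\]
Here $\ln s\geq\sqrt{\kappa\theta}+C_1\ln\theta$, while $\ln\ln(s+3)\leq C\ln\theta+\ln C_1$. For large $C_1$ we get $\IE W\geq\sqrt\theta+3$ for all $\theta\geq2$, and~\eqref{claim} follows.

By~\eqref{lambda}, \eqref{claim} and Proposition~\ref{p_tail} with $\alpha=1$,
\[
 \IP_x\big[T\leq\theta|E|\big]\leq\frac5\lambda\,e^{-\lambda|E|}.
\]
We have $|E|\geq n/2$, $\lambda\geq\theta^{-C}e^{-\sqrt{\kappa\theta}}$ and $\ln(5/\lambda)\leq C\sqrt\theta$. An application of~\eqref{absorb} finishes the proof.
\end{proof}

For general graphs, Proposition~\ref{p_width} is replaced by a comparison with independent variables.

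\begin{proof}[Proof of Theorem~\ref{t_general}]
All constants in this proof are absolute. Put
\[
 b^2=\frac n{|E|},\qquad\eps=\frac1{10\theta},\qquad m=\lceil\theta^{C_1}e^\theta\rceil,\qquad s=\lceil112\,m\theta\eps^{-2}\rceil,
\]
and take $\lambda$ as in~\eqref{lambda}. We claim that
\begin{equation}
\label{claim2}
 \IE W_+^2\geq(\theta+5)b^2 .
\end{equation}
If $\gamma\geq14\theta n$, this follows from~\eqref{two}. So assume that $\gamma<14\theta n$.

Choose $m$ independent uniform times in $\{0,\ldots,s\}$, and let $v_1,\ldots,v_m$ be the positions of $X$ at these times. Call $i$ \emph{good} if
\[
 \sum_{j\neq i}\big(\1{v_j=v_i}+P(v_j,v_i)\big)\leq\eps .
\]
Given $v_i=v$, reversibility and~\eqref{two} show that each summand has expectation at most $8g_v/s$. By Markov's inequality,
\begin{equation}
\label{good}
 \IE\frac{\1{i\text{ is good}}}{\deg v_i}\geq\frac1{2|E|}\sum_v\Big(1-\frac{8mg_v}{\eps s}\Big)\geq\frac{b^2}2(1-\eps).
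\end{equation}

Condition on the walk and the times. The vertices $v_i$ with good $i$ are distinct; call their set~$U$. The restriction of $P$ to $U$ has column sums at most~$\eps$, and hence spectral radius at most~$\eps$. It is self-adjoint for the weights $\deg v$, and $\lambda\leq\eps$. So, for $f$ supported on~$U$,
\[
 \|f\|_\lambda^2\leq(1+2\eps)\sum_vf(v)^2\deg v .
\]
The inverse of the form on the left is the conditional covariance of $\eta^\lambda$ on~$U$, given its values off~$U$. Therefore $\eta^\lambda|_U$ is distributed as the sum of the vector with coordinates $Z_i/\sqrt{(1+2\eps)\deg v_i}$ and an independent centred vector, where $Z_1,\ldots,Z_m$ are independent standard normal variables. By Jensen's inequality,
\[
 \IE W_+^2\geq\frac1{1+2\eps}\,\IE\max_{i\leq m}\frac{\1{i\text{ is good}}}{\deg v_i}(Z_i)_+^2 .
\]
Keep only the index at which $Z_i$ is largest. This index is uniform and independent of the largest value. By~\eqref{good} and the standard bound $\IE\max_i(Z_i)_+^2\geq2\ln m-C\ln\ln m$,
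\[
 \IE W_+^2\geq(1-3\eps)\,b^2(\ln m-C\ln\ln m).
\]
For large $C_1$ the last bracket exceeds $\theta+10$, which proves~\eqref{claim2}.

Take $\alpha=b/\theta$. Then $\IE(W-\alpha)_+^2\geq b^2(\sqrt{\theta+5}-1/\theta)^2\geq b^2(\theta+2)$. Since $b^2\geq1/n$, Proposition~\ref{p_tail} and~\eqref{lambda} give
\[
 \IP_x[T\leq\theta n]\leq\frac{5n\theta^2}\lambda e^{-\lambda n}\leq\frac{10\theta^2}{\lambda^2}e^{-\lambda n/2}.
\]
As $\lambda\geq\theta^{-C}e^{-\theta}$, the theorem follows from~\eqref{absorb}.
\end{proof}

We now turn to the sharpness statements.

\begin{proof}[Proof of Theorem~\ref{t_lower}]
As in~\cite{CGPV}, we make the walk cover the torus one region at a time. It is kept in each region by a drift that acts only outside that region.

Define $\rho$ and $w$ by
\[
 2\ln\rho=\sqrt{\kappa\theta}-C_1\ln\theta,\qquad w=\rho/\ln\rho .
\]
The constant $C_1\geq1$ is chosen below, and then $\theta$ is taken large enough for $\rho$ and $N/\rho$ to be large. Cut the torus into $J^2$ congruent squares or $60^\circ$ rhombi, of diameter between $\rho/2$ and $2\rho/3$. Put $m=n/J^2$, which is of order~$\rho^2$. Order the pieces so that the first contains $x$ and consecutive ones share a side. Let $Q_i$ be the $4$-neighbourhood of the $i$th piece. Set $x_0=x$, choose vertices $x_i\in Q_i\cap Q_{i+1}$ for $0<i<J^2$, and choose any vertex $x_{J^2}\in Q_{J^2}$. \emph{Stage}~$i$ consists in starting from $x_{i-1}$, covering~$Q_i$, and then reaching~$x_i$.

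Fix $i$. Let $\chi$ be the convolution of $(\dist(\cdot,Q_i)/w-3)_+$ with a smooth probability kernel of radius~$w$. Then $\chi\geq0$, and $\chi$ vanishes within distance $2w$ of~$Q_i$. Moreover,
\[
 \chi\geq\dist(\cdot,Q_i)/w-4,\qquad|\nabla^2\chi|\leq Cw^{-2}.
\]
Let $h=e^{-\chi}$, and give the edge $\{u,v\}$ the conductance $h(u)h(v)$. These conductances add up to at most $\frac{dm}2(1+C/\ln\rho)$. By Lemma~\ref{l_flow}, the resistance diameter of $Q_i$ in this network is at most $\frac2\kappa\ln\rho+C\ln\ln\rho$. By Lemma~\ref{l_matthews}, the network walk completes stage $i$ in expected time at most
\[
 \frac{dm}{2\kappa}(2\ln\rho+C\ln\ln\rho)^2\leq\frac{dm}2(\theta-1),
\]
if $C_1$ is large enough. So it completes the stage within $\theta dm/2$ steps with probability at least~$1/\theta$.

Consider a path $(u_0,\ldots,u_t)$ with $h(u_0)=h(u_t)=1$. The ratio of its probability for simple random walk to its probability for the network walk is $\prod_{j<t}Ph(u_j)/h(u_j)$. Each vertex is the barycentre of its neighbours, so $Ph\geq e^{-P\chi}\geq he^{-C/w^2}$. Thus simple random walk completes stage $i$ within $\theta dm/2$ steps with probability at least
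\[
 \theta^{-1}\exp(-C\theta m/w^2)\geq e^{-C\theta^2}.
\]
Since $J^2\theta dm/2=\theta|E|$, the strong Markov property gives $\IP_x[T\leq\theta|E|]\geq e^{-C\theta^2J^2}$. Finally, $J^2\leq Cn\rho^{-2}=Cn\theta^{C_1}e^{-\sqrt{\kappa\theta}}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t_const}]
Only part~(ii) remains. Put the origin at the centre of a tile if $d=4,6$, and at a corner if $d=3$. For large even~$N$, let $G_N$ be the quotient of $\TT_{d,N}$ by $z\mapsto-z$. This is a simple graph drawn on a sphere, which is flat except at four cone points. It has order $N^2$ vertices, and all but at most four of them have degree~$d$. These graphs form the first sequence.

For the second, let $L=\lfloor\ln^{1/4}N\rfloor$ and choose a maximal set $E'$ of edges of $G_N$ at mutual distances at least~$L$. Subdivide each edge of $E'$ by a new vertex, and attach to this vertex a path of length~$L^3$. The new graph is planar, with degrees at most~$d$. It has order $N^2L$ vertices, while $|E|-n=O(N^2)$. Hence $|E|/n\to1$. We treat both sequences together, with $E'=\emptyset$ for the first. In both, $\ln n\sim2\ln N$.

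Apply Lemma~\ref{l_flow} to a fundamental parallelogram of the torus, with $w=\rho/20$, and project the flows to~$G_N$. Each edge has a bounded number of preimages, subdivision at most doubles the energy, and $L^3=o(\ln N)$. So $R_{\max}\leq C\ln N$.

Outside bounded neighbourhoods of the cone points, the sphere is covered by $O(\ln N)$ disks such that the concentric disks of twice the radius are flat and embedded. Their diameters can be taken between a large constant and~$N$. Apply Lemma~\ref{l_flow} in one such disk, again with $w=\rho/20$. The flow has energy at most $\frac2\kappa\ln N+C$ in~$G_N$. By the pointwise bound on the flow, the subdivisions add at most
\[
 \sum_{e\in E'}I(e)^2\leq C+CL^{-2}\ln N .
\]
Every vertex is within graph distance $L^3+C$ of a lattice vertex in one of the disks. Therefore $V$ is a union of $O(\ln N)$ sets $A_j$, each of resistance diameter at most $D=(1+o(1))\kappa^{-1}\ln n$.

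Comparison with independent normal variables of variance $D/2$ gives $M(A_j)\leq\sqrt{D\ln n}$. Pin the free field at a vertex. By~\eqref{conc}, each $\max_{A_j}\eta$ has Gaussian tails with variance parameter~$R_{\max}$. A union bound gives
\[
 M(V)\leq\sqrt{D\ln n}+C\sqrt{R_{\max}\ln\ln N}=(1+o(1))\kappa^{-1/2}\ln n .
\]
The claim now follows from~\eqref{zhai_up}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t_cond}]
Constants here may depend on~$D$. Let $A=ND\cap\Z^2$, and let $p$ be the probability that simple random walk, started at a neighbour of~$0$, covers $A$ before hitting~$0$. The potential kernel equals $1$ at the starting point and is at most $C\ln N$ on~$A$. By the definition of the Doob transform, $\widehat S$ covers $A$ with probability at most $Cp\ln N$.

Apply Lemma~\ref{l_dom} and Proposition~\ref{p_width} to boxes increasing to~$\Z^2$. By recurrence, the covering probabilities and the resistances converge, and on $\Z^2$ one has $R(x,y)=a(x-y)/2$. Hence $p\leq3\,\IP[\max_A\eta\leq1]$, where $\eta$ has covariance $\frac14(a(x)+a(y)-a(x-y))$. Also, Proposition~\ref{p_width} holds for this field with $\kappa=2\pi$.

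Choose $J=\lfloor\ln N\rfloor$ discrete disks $A_j\subset A$, with radii and mutual distances at least $cN/\ln N$. Let $Y=J^{-1}\sum_j\max_{A_j}\eta$. Then
\[
 \IE Y\geq\frac{2\ln N-C\ln\ln N}{\sqrt{2\pi}} .
\]
The variable $Y$ is the maximum of the Gaussian variables $J^{-1}\sum_j\eta(x_j)$ over $x_j\in A_j$. By the covariance formula, each of them has variance at most $(\ln N+C\ln\ln N)/(2\pi)$. So~\eqref{conc} gives
\[
 p\leq3\,\IP[Y\leq1]\leq3\exp\Big(-\frac{(2\ln N-C\ln\ln N)^2}{2(\ln N+C\ln\ln N)}\Big)\leq N^{-2}\ln^CN. \qedhere
\]
\end{proof}

\end{document}
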